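# The universal jump at the roughening transition of the Solid-On-Solid model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study integer-valued height functions on $\mathbb Z^2$ whose interaction energy $W$ is convex, super-Gaussian and negative definite. This class contains $W(x)=|x|^p$ for $1\le p\le 2$, and in particular the Solid-On-Solid model. We prove that:

- At the roughening point the surface converges to the Gaussian free field with effective temperature exactly $2/\pi$. The variance of the height at the center of a box of side $L$ is $(\pi^{-2}+o(1))\log L$.
- A Gaussian limit holds in the whole rough phase, and its effective temperature is continuous up to the roughening point.

The effective temperature thus jumps from $2/\pi$ to $0$, as predicted by Nelson and Kosterlitz. This was recently established for quadratic interactions by a renormalization group analysis. The proof given here uses no expansion around a Gaussian measure.

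## 1 Introduction

The surface of a crystal is commonly modeled by a function $h:\mathbb Z^2\to\mathbb Z$ with formal Hamiltonian
$$\mathscr H(h)=\beta\sum_{x\sim y}W(h_x-h_y).$$
The main examples are the Solid-On-Solid (SOS) model, $W(x)=|x|$, and the discrete Gaussian model, $W(x)=x^2$. The surface is localized at low temperature and rough at high temperature. In the rough phase it is expected to look like $\sqrt\kappa$ times a Gaussian free field, for an *effective temperature* $\kappa=\kappa(\beta)$.

Neither $\kappa(\beta)$ nor the roughening point $\beta_R$ is expected to have a closed form. The theory of Berezinskii, Kosterlitz and Thouless nevertheless predicts the value of $\kappa(\beta_R)$. The integer constraint acts on the free field like a potential $\cos(2\pi h)$, whose effect in a box of side $L$ has order $L^{2-\pi\kappa}$. The rough phase should therefore end exactly when $\kappa$ reaches $2/\pi$, whatever the interaction. This is the *universal jump* [NK]. We prove it for a class of interactions that includes the SOS model.

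#### Motivation and related literature

The roughening transition goes back to Burton, Cabrera and Frank [BCF], and Chui and Weeks [CW] related it to the Coulomb gas. Fröhlich and Spencer [FS] proved that the SOS and discrete Gaussian models have a rough phase; see [AHPS, OS] for $|x|^p$. For super-Gaussian interactions, Lammers [L] proved that the rough phase is closed and that variances there grow at least logarithmically, with a universal but unspecified constant. He conjectured a Gaussian limit throughout this phase.

For the discrete Gaussian model, the Gaussian limit at high temperature is due to Bauerschmidt, Park and Rodriguez [BPR]. The work closest to ours is the preprint [O1], which proves the limit up to $\beta_R$, and the universal jump, for all finite-range square-symmetric *quadratic* interactions containing the nearest neighbors. A companion preprint [O2] finds the critical exponent of the XY model. Gaussian limits are also known for the six-vertex model [DKLM, ADHLM] and for Lipschitz functions on the triangular lattice [O3]. We know of no earlier determination of $\kappa(\beta_R)$ for $|x|^p$ with $p<2$.

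Our starting point is the work of Mihailescu and Peled [MP]. They show that a planar surface between two hard walls has exponentially decaying correlations at every temperature, so the walls destroy the transition. Here we remove the walls and describe the transition itself, for all non-constant interactions of [MP, Theorem 1.6] that have a rough phase. Their percolation representation is used throughout.

### 1.1 Main results

Call $W:\mathbb Z\to\mathbb R$ *admissible* if it is even, convex and non-constant, and is both

- *super-Gaussian*: $W(n+1)-2W(n)+W(n-1)$ is non-increasing in $n\ge0$;
- *negative definite*: $e^{-\beta W}$ is a positive definite function on $\mathbb Z$ for every $\beta>0$.

The last condition holds if each $e^{-\beta W}$ is a mixture of Gaussians. In particular, $|x|^p$ is admissible for $1\le p\le2$.

Let $\mu_L$ be the model in $B_L=[-L,L]^2\cap\mathbb Z^2$ with zero boundary values. Call $\beta$ *rough* if $\sup_L\mu_L(h_0^2)=\infty$. By Lemma 2.1 below, the Peierls argument and [L], the rough values form an interval $(0,\beta_R]$ with $\beta_R<\infty$. For $|x|^p$ one has $\beta_R>0$ by the works cited above.

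Write $h(f)=\sum_xf(x)h_x$, and $f_L=L^{-2}f(\cdot/L)$ for $f$ on $\mathbb R^2$. Let $\Gamma_U$ be the Gaussian free field with covariance $(-\Delta_U)^{-1}$ and zero boundary values. Set $Q=(-1,1)^2$.

**Theorem 1.1** (Universal jump). *Let $W$ be admissible with $\beta_R>0$, and let $\beta=\beta_R$. For every $f\in C_c^\infty(Q)$, the law of $h(f_L)$ under $\mu_L$ converges to that of $\sqrt{2/\pi}\,\Gamma_Q(f)$ as $L\to\infty$. Moreover,*
$$\mu_L(h_0^2)=\Big(\frac1{\pi^2}+o(1)\Big)\log L .$$

**Theorem 1.2** (The rough phase). *Let $W$ be admissible with $\beta_R>0$. There is a continuous function $\kappa:(0,\beta_R]\to[2/\pi,\infty)$ such that, for $\beta\le\beta_R$ and $f\in C_c^\infty(Q)$, the law of $h(f_L)$ under $\mu_L$ converges to that of $\sqrt{\kappa(\beta)}\,\Gamma_Q(f)$, and $\mu_L(h_0^2)=(\kappa(\beta)/2\pi+o(1))\log L$.*

For $\beta>\beta_R$, correlations decay exponentially [L] and the limit is zero. With heights in $2\pi\mathbb Z$, the value $2/\pi$ becomes $8\pi$.

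### 1.2 Organization of the paper and proof ideas

As in [O1], we identify $\kappa(\beta_R)$ by showing that the rough phase is open wherever $\kappa>2/\pi$. Our proof of openness is different. It follows the compactness method of Avellaneda and Lin [AL] in homogenization.

Section 2 collects correlation inequalities. Section 3 proves estimates that need only roughness. The main one says that the oscillation of a boundary condition decays from one scale to the next. This allows a contraction at one scale to be iterated.

Section 4 studies scales at which the covariance is close to that of $\sqrt\kappa\,\Gamma$. A crossing inequality gives $\kappa\ge2/\pi$. We then show that a boundary condition influences the microscopic configuration far inside only through the macroscopic field. To see this, we cut the annulus with a massive wall and compute the effect of removing the wall. A Gaussian computation then shows that the influence on odd, rotation-invariant observables decays across a scale ratio $M$ like $M^{-\min(\pi\kappa,3)}$.

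Section 5 uses reflection positivity to produce such scales. Section 6 applies the contraction to a smoothed Laplacian of $h$. When $\pi\kappa>2$ the resulting errors are summable over scales. The covariance then stays Gaussian at all larger scales, even if $\beta$ is increased slightly.

## 2 Preliminaries and notation

Throughout, $\beta$ lies in a fixed compact interval $J\subset(0,\infty)$ with $\beta_R$ in its interior. Constants may depend on $W$ and $J$. Integer parts are omitted, and *dyadic* means a power of two.

A *gradient observable* is a function of $h$ that is unchanged when an integer constant is added to $h$. For a signed measure $\sigma$, let $\|\sigma\|_{B_r}$ be its total variation norm on the gradient observables of $B_r$.

### 2.1 Domains

Put $w=e^{-\beta W}$ and $w_b(n)=w(b+|n|)$. A *domain* is a finite set $D\subset\mathbb Z^2$ with an integer $b_e\ge0$ on each boundary edge; by default $b_e=0$. A *boundary condition* assigns an integer $\xi_e$ to each boundary edge, and its *range* is $\max\xi-\min\xi$. We set
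$$\mu_D^\xi(h)\propto\prod_{xy\subset D}w(h_x-h_y)\prod_{e=xy,\ x\in D,\ y\notin D}w_{b_e}(h_x-\xi_e).$$
The measure $\mu_D=\mu_D^0$ is called *flat*.

The function $W(b+n)-W(n)$ is concave and non-decreasing in $n\ge0$. Up to a constant, it is therefore a mixture of the negative definite functions $\min(|n|,r)$, $r\le\infty$. It follows that $W(b+|\cdot|)$ is admissible.

By convexity, the weight satisfies the FKG lattice condition jointly in $(h,\xi)$. We use the following standard consequences.

**(M)** The measure $\mu_D^\xi$ increases with $\xi$, and the likelihood ratio between corresponding marginals is an increasing function. If $|\xi|\le N$, then $\mu_D^\xi$ and $\mu_D$ can be coupled so that the two surfaces differ by at most $N$ everywhere.

### 2.2 Correlation inequalities

Consider a finite graph with admissible edge weights $w_e$ and height zero at one vertex. For an integer edge shift $a$ and a real source $g$, put
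$$Z(a,g)=\sum_he^{h(g)}\prod_ew_e(\nabla_eh+a_e).$$
Boundary conditions are special shifts.

To *stiffen* the model is to multiply the weight by $e^{-U(\ell(h))}$, with $U$ negative definite and $\ell$ an integer linear form. Examples are increasing $b_e$ on an unshifted edge, adding a mass $m^2h_x^2$, and (as a limit) imposing $\ell(h)=0$.

The next lemma combines the duplication argument of Ginibre [G] with that of Regev and Stephens-Davidowitz [RS]; see also [AHPS].

**Lemma 2.1.**

1. *For pairs $x=(a,g)$ and $y=(a',g')$ we have $Z(x)^2Z(y)^2\le Z(x+y)Z(x-y)Z(0)^2$. Also $Z(a,0)\le Z(0)$.*
2. *Stiffening does not increase $Z(x)/Z(0)$. In particular, it does not increase flat variances.*
3. *For every $\xi$ and $f$, the variance of $h(f)$ under $\mu_D^\xi$ is at least its variance under $\mu_D$.*
4. *(Gaussian domination.) Suppose $h(f)=\sum_ej_e\nabla_eh$ for a flow $j$. Under a flat measure, $\mathbb Ee^{h(f)}\le e^{C\|j\|_2^2}$ if $\|j\|_\infty\le c$. Hence $\|h(f)\|_p\le C_p\|j\|_2$ for every $j$.*

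*Proof.* Up to a constant, a negative definite function is a limit of functions $\int(1-\cos n\theta)\,d\nu(\theta)$ with $\nu\ge0$. We have $\cos\theta(X+Y)+\cos\theta(X-Y)=2\cos\theta X\cos\theta Y$. Therefore
$$K(X,Y)=\prod_ew_e(X_e+Y_e)\,w_e(X_e-Y_e)$$
is positive semidefinite on each coset of $\mathbb Z^E$ in $(\frac12\mathbb Z)^E$. Write $K(X,Y)=\langle k(X),k(Y)\rangle$.

Represent two configurations as $s+d$ and $s-d$, with $s,d$ half-integer valued and equal modulo $1$. Put $v(a,g)=\bigoplus\sum_se^{s(g)}k(\nabla s+a/2)$, the direct sum running over the classes of $s$ modulo $1$. Then $Z(x)Z(y)=\langle v(x+y),v(x-y)\rangle$, and Cauchy–Schwarz gives the first claim. The bound $Z(a,0)\le Z(0)$ follows from $\hat w_e\ge0$ by Fourier inversion.

The same substitution gives
$$Z(x)Z(0)\big(\mathbb E^0-\mathbb E^x\big)[\cos\theta\ell(h)]=2\sum_{s,d}K(\nabla s+\tfrac a2,\nabla d+\tfrac a2)\,e^{s(g)}\sin\theta\ell(s)\;e^{d(g)}\sin\theta\ell(d)\ge0 .$$
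Differentiating in the strength of $U$ proves (2). For (3), take $x=(a,0)$ and $y=(0,tf)$ in (1) and let $t\to0$. For (4), note that the gradient field is obtained from independent edge variables of law proportional to $w$ by stiffening. ∎

We call $\|j\|_2^2$ the *energy* of $j$. Suppose the boundary edges of $D$ are split into two *terminals*; edges joining the two terminals directly are allowed. We write $Z_D(s)$ for the partition function with values $s$ and $0$ on the terminals. It is proportional to the law of their height difference when that difference is summed over. This law is maximal at $0$. So it gives mass at least $c$ to $0$ whenever a unit flow of bounded energy joins the terminals.

### 2.3 The percolation representation

We use the representation of [MP, Section 4.1]; see also [CP]. Fix an integer *level* $k$. Given $h$, open each edge with end heights $u,v$ independently with probability
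$$1-\frac{w(|u-k|+|v-k|)}{w(u-v)}.$$
On a boundary edge, use $v=\xi_e$ and $w_{b_e}$. Different levels are sampled independently given $h$.

A cluster containing an edge is *positive* or *negative* according to the side of $k$ on which it lies. A closed edge has weight $w(|u-k|+|v-k|)$. Hence, if we reveal some clusters with their heights, the rest of the surface has a law $\mu_{D'}^{\xi'}$, with $\xi'=k$ on the revealed closed edges.

Let $\omega$ be the configuration at level $0$, and let $\leftrightarrow$ denote connection in $\omega$. Under a flat measure the clusters of $\omega$ have independent symmetric signs, so
$$\mathbb E\,h_xh_y=\mathbb E\big[|h_x||h_y|;\,x\leftrightarrow y\big].$$

On any finite graph with convex super-Gaussian edge potentials and boundary values $\xi\ge0$, the law of $|h|$ satisfies the FKG lattice condition [LO, Theorem 2.8]. Given $|h|$, the configuration $\omega$ is an FK-Ising model with couplings increasing in $|h|$. This gives:

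**(A)** For $\xi\ge0$, with or without a mass, $(|h|,\omega)$ is positively associated. It decreases stochastically when vertices are pinned to $0$, when mass is added, or when $b_e$ is raised on edges with $\xi_e=0$.

**Lemma 2.2.** *For $t\ge1$, the positive open edges of level $t$ can be obtained from those of level $0$ by independent thinning, with a retention probability that increases with the end heights.*

*Proof.* It suffices to treat $t=1$. The sequence $u(n)=w(n-1)-w(n+1)$, $n\ge1$, is log-concave, because $w$ is log-concave and $W(n+1)-W(n-1)$ is concave. For end heights $a,b\ge1$, the retention probability $\varrho$ satisfies
$$\frac1{1-\varrho}=\frac{w(a-b)-w(a+b)}{u(a+b-1)}=\sum_{j=0}^{\min(a,b)-1}\frac{u(a+b-1-2j)}{u(a+b-1)}.$$
Both the terms and their number increase with $a$ and $b$. ∎

## 3 Estimates in the rough phase

Let $G_\ell$ be the covariance matrix of $\mu_\ell$. We say that $\beta$ is *rough up to scale $L$* if its operator norm satisfies $\|G_\ell\|\ge c_0\ell^2$ for all $1\le\ell\le L$.

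Lammers' gap theorem [L] states that, for rough $\beta$ and $\ell\ge8000$, the average of $h$ over a concentric square of radius about $\ell/8$ has variance at least a universal constant. By Gaussian domination, the same holds for the average over a sufficiently thin macroscopic annulus. We may therefore fix $c_0\le1/100$ so that $\|G_\ell\|\ge2c_0\ell^2$ for all $\ell$ and all rough $\beta\in J$.

In this section $\beta$ is rough up to the scale $r$ or $L$ named in each statement. Since $\|G_\ell\|$ increases with $\ell$, multiplying that scale by a fixed factor only changes constants.

### 3.1 Circuits and crossings

Let $\omega^N$ consist of the edges of $\omega$ with $|h|>N$ at both ends.

**Lemma 3.1.** *There is a constant $K_0$ such that the following hold.*

1. *Under $\mu_{K_0r/2}$, with probability at least $c$, $\omega$ has a circuit surrounding $B_{4r}$ in $B_{8r}$.*
2. *Fix $R$. Under a flat measure with $D\subset B_{Rr}$, the probability that $\omega^N$ has a path of diameter $r$ tends to $0$ as $N\to\infty$, uniformly in $r$ and $D$.*
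3. *If $D\supset B_{K_0r}\setminus B_r$, with the inner and outer boundaries as terminals, then $Z_D(s)\ge e^{-Cs^2}Z_D(0)$.*

*Proof.* Bounded $r$ causes no difficulty, so let $r$ be large. We use [KST, Theorem 1]. It states that for a positively associated bond percolation with all symmetries of $\mathbb Z^2$, the probability of crossing a rectangle the long way is at least $\psi$ of the probability of crossing it the short way. Here $\psi$ is an increasing homeomorphism of $[0,1]$ that depends only on the aspect ratio.

Select each row and column of $\mathbb Z^2$ independently with probability $1/(2r)$. Put $h=0$ on the selected lines and independent flat measures in the cells between them. By (A), $\omega^N$ is positively associated under this law, and it has all lattice symmetries.

Suppose that under $\mu_r$, with probability $p$, $\omega^N$ has a path of diameter $\varepsilon r$. With probability at least $c$ no selected line meets $B_r$. By (A) and [KST], $\omega^N$ then has a circuit surrounding $B_{4r}$ in $B_{8r}$ with probability $p'=p'(\varepsilon,p)>0$. The cell of the origin lies in $B_{K'r}$ except with probability $p'/2$, for some $K'=K'(\varepsilon,p)$. So by (A) the circuit has probability at least $p'/2$ under $\mu_{K'r}$.

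Given the outermost such circuit and its sign, the mean height inside exceeds $N$ in absolute value. The average of $h$ over $B_r$ has bounded variance, so $N$ is bounded in terms of $\varepsilon$ and $p$. With (A), this proves (2).

For (1), let $f\ge0$ be a unit top eigenvector of $G_r$. Then
$$c_0r^2\le\mathbb E\sum_{\mathcal C}\Big(\sum_{x\in\mathcal C}f(x)|h_x|\Big)^2,$$
the sum running over clusters. Cover $B_r$ by squares $q$ of side $2\varepsilon r$, with bounded overlap, so that each cluster of diameter at most $\varepsilon r$ lies in one of them. These clusters contribute at most $\sum_q\operatorname{Var}h(f1_q)\le C\varepsilon^2\log(1/\varepsilon)r^2$. If a larger cluster exists with probability $p$, the larger clusters contribute at most $p^{1/2}\|h(f)\|_4^2\le Cp^{1/2}r^2$. Hence $p\ge c$ for a small fixed $\varepsilon$, and (1) follows from the case $N=0$ above.

For (3), let $A=B_{K_0r/2}\setminus B_{2r}$. Under $\mu_{K_0r/2}$, reveal $h$ on $B_{2r}$ and the negative clusters of level $1$ that meet $B_{2r}$. A positive circuit from (1) confines them to $B_{8r}$, so they are confined with probability at least $c/2$. The remaining inner boundary values are at least $1$.

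By (M) and Lemma 2.1(2), each confined outcome has probability at most $Z_A(1)/Z_A(0)$ times its probability under outer boundary value $1$. Summing over outcomes gives $Z_A(1)/Z_A(0)\ge c/2$. By Lemma 2.1(2) the same bound holds for $D$. Lemma 2.1(1) then bounds the second differences of the even function $\log Z_D$ from below. ∎

**Lemma 3.2** (Absolute continuity). *For all $N$ and $\varepsilon>0$ there is $\delta>0$ with the following property. If $B_{K_0r}\subset D$, $|\xi|\le N$, and $\mathcal A$ depends on $h|_{B_r}$, then $\mu_D(\mathcal A)\le\delta$ implies $\mu_D^\xi(\mathcal A)\le\varepsilon$.*

*Proof.* Let $p^\xi$ be the law of $h|_{B_r}$ under $\mu^\xi_D$. Lemmas 2.1(1) and 3.1(3), applied in $D\setminus B_r$, give $p^0(x+1)p^0(x-1)\ge c\,p^0(x)^2$. By Cauchy–Schwarz, $p^k(\mathcal A)\le Cp^{k\pm1}(\mathcal A)^{1/2}$ for constant boundary values $k$. This proves the claim for constant $\xi$.

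In general, $\phi=dp^\xi/dp^{-N}$ is increasing by (M). Hence
$$p^\xi(\mathcal A)\le Tp^{-N}(\mathcal A)+p^N(\phi>T).$$
The last term is small for large $T$, because $p^{-N}(\phi>T)\le1/T$. ∎

**Lemma 3.3.** *Fix $R$. Then $\mu_D(B_{\delta L}\leftrightarrow B_L^c)\to0$ as $\delta\to0$, uniformly in $D\subset B_{RL}$ and $L\ge1/\delta$.*

*Proof.* By (A) take $D=B_{RL}$. Reveal $h$ outside $B_{L/2}$. Whenever a revealed vertex has $|h|>N$, reveal its edges and the other ends of the open ones. For large $N$, Lemma 3.1(2) shows that the unrevealed domain $D'$ contains $B_{L/4}$ with high probability. Its boundary values lie in $[-N,N]$. By (M), applied to each sign, it suffices to bound the probability $\pi$ under $\mu_{D'}^N$ that the set $\mathcal C$ of vertices connected to the boundary meets $B_{\delta L}$.

Let $\rho$ be the uniform probability on $B_{\delta L}$ and let $v=\operatorname{Var}h(\rho)$. Make $h$ constant on $B_{\delta L}$ and on each of a geometric sequence of concentric squares. This stiffening turns $h(\rho)$ into a sum of independent height differences, so Lemma 3.1(3) gives
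$$v\ge c\log(1/\delta).\tag{3.1}$$

Put $\nu=\sum_{x\in\mathcal C}\rho(x)h_x\ge0$. This is the conditional mean of $h(\rho)$ given $\mathcal C$ and its heights, so $\mathbb E\nu=N$. The conditional variance is at most $v$ by Lemma 2.1(2). If $\mathcal C$ meets $B_{\delta L}$, it is at most $C$, since $\rho$ can then be routed to $\mathcal C$ along concentric squares with bounded energy. Therefore
$$\pi\,(v-C)\le\mathbb E\nu^2\le(\mathbb E\nu)^{2/3}(\mathbb E\nu^4)^{1/3}\le C_N\log^{2/3}(1/\delta).\qquad∎$$

For an integer interval $I$, let $\mathrm{Bad}_L(I)$ be the event that $B_L$ is joined to $B_{2L}^c$ by a positive cluster of level $\max I$ or by a negative cluster of level $\min I$.

**Lemma 3.4.** *If $D\subset B_{RL}$ and $u\le\xi\le v$, then $\mu_D^\xi\big(\mathrm{Bad}_L([u-t,v+t])\big)\le C_Re^{-ct}$.*

*Proof.* By (M) and symmetry it suffices to consider positive clusters of level $t\ge1$ under a flat measure. For bounded $L$, use Gaussian domination.

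For large $L$, Lemma 3.3 and (A) show that, with probability at least $c_R$, no cluster of $\omega$ joins $B_L$ to $B_{2L}^c$. Revealing clusters leaves a flat measure. So the number of such crossing clusters has geometric tails, and its mean is at most $C_R$.

Fix a crossing cluster $\mathcal C$ of level $t$, with its heights and edges. Its probability is $Z_{D\setminus\mathcal C}(t)/Z_{D\setminus\mathcal C}(0)$ times the probability of the same cluster lowered to level $0$. Send a unit flow from $\mathcal C$ to the boundary of $D$ along $L$ parallel lines. It has energy at most $CR$, so Gaussian domination bounds the ratio by $C_Re^{-ct}$. Now sum over $\mathcal C$. ∎

### 3.2 Decay of oscillations

An *$(L,n)$-state* is a measure $\mu_D^\xi$ with $B_L\subset D\subset B_{2L}$ and range at most $n$. For boundary values $y$ of $B_{3L}$, and a positive measure $\sigma$ that is Gibbs in $B_{3L}$, put
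$$q_L(y,n)=\min_{\max I-\min I\le n}\mu^y_{B_{3L}}(\mathrm{Bad}_L(I)),\qquad q_L(\sigma,n)=\int q_L(y,n)\,d\sigma .$$
Take the best $I$ for each $y$, and reveal $h$ outside $B_{2L}$. Then reveal the positive clusters of level $\max I$ and the negative clusters of level $\min I$ that meet $B_{2L}^c$. This shows:

**(S)** On $B_L$, the measure $\sigma$ is a mixture of $(L,n)$-states plus a positive remainder of mass $q_L(\sigma,n)$.

Set $\theta=9/10$.

**Lemma 3.5.** *There is a dyadic constant $K$ such that, if $\beta$ is rough up to scale $KL$ and $n\le\sqrt L$, then every $(KL,n)$-state $\nu$ satisfies $q_L(\nu,\theta n)\le Ce^{-cn}$.*

*Proof.* We may assume that $n$ is large and $|\xi|\le k=\lceil n/2\rceil$. Put $t=\lceil k/2\rceil$ and $s=\lceil k/10\rceil$.

Reveal the negative clusters of level $0$ attached to the boundary. The remaining boundary values lie in $[0,k]$. Let $\mathcal A$ be the event that these clusters meet $B_{4L}$. It is determined outside $B_{3L}$, so we may choose $I=[-s,k+s]$ on $\mathcal A^c$ and $I=[-k-s,t+s]$ on $\mathcal A$. Both intervals have length at most $\theta n$.

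Lemma 3.4 bounds the probability of $\mathrm{Bad}_L(I)$ on $\mathcal A^c$. Applied to $\nu$ itself, it also handles the level $-k-s$. On $\mathcal A$, reveal next the union $\mathcal C$ of the positive clusters of level $t$ attached to the boundary. The remaining boundary values lie in $[0,t]$. If $\mathcal C$ avoids $B_{4L}$, Lemma 3.4 handles the level $t+s$. It remains to bound the probability that $\mathcal C$ meets $B_{4L}$, given the first exploration, on $\mathcal A$.

The first exploration contains a path $\Sigma\subset B_{KL/K_0}$ from $B_{4L}$ to the boundary of that box. Raise the values on all original boundary edges to $k$. Then release all revealed vertices except $\Sigma$, which is kept at height $0$ with $b=0$. By (M), (A) and Lemma 2.2, these steps increase the probability in question. Let $D'$ be the resulting domain, with terminals $\Sigma$ and the outer boundary.

Compare this measure with the one in which $\Sigma$ has height $t$. For each value of $\mathcal C$, the ratio of the two probabilities is
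$$\frac{Z_{D'\setminus\mathcal C}(t)}{Z_{D'\setminus\mathcal C}(0)}\cdot\frac{Z_{D'}(k-t)}{Z_{D'}(k)} .$$
By Lemma 3.1(3), the second factor is at most $e^{Ck^2}$, with $C$ independent of $K$.

If $\mathcal C$ meets $B_{4L}$, each square $\partial B_r$ with $4L\le r\le KL/K_0$ contains an arc from $\Sigma$ to $\mathcal C$. Send a flow $c't/r$ along this arc, with $c'$ small. For large $K$, Gaussian domination bounds the first factor by $2\exp(-ct^2\log(K/4K_0))$. Choose $K$ large and sum over $\mathcal C$. ∎

Together with (S), the lemma gives, for positive $\sigma$ Gibbs in $B_{3KL}$ and $n\le\sqrt L$,
$$q_L(\sigma,\theta n)\le q_{KL}(\sigma,n)+Ce^{-cn}\sigma(1).\tag{3.2}$$

Call a probability measure $\mu$ *regular at scale $\ell$* if it is Gibbs in $B_{3\ell}$ and $q_\ell(\mu,n)\le Ce^{-cn}$ for $n\le\sqrt\ell/2$. Start from Lemma 3.4 and iterate (3.2). This shows that a flat measure with $B_{3L}\subset D\subset B_{RL}$ is regular at all scales $\ell\le L$, with a constant depending only on $R$.

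Let $\Pi$ be the projection on signed measures that averages over the four lattice rotations and takes the odd part under $h\mapsto-h$.

**Lemma 3.6** (Iteration). *There is $C_*$ with the following property. Let $0<a'<a\le3$, let $M$ be a power of $K$, let $N\ge C_*(1+a\log M)$, and let $4N^2\le\ell\le L$. Let $\mu,\mu'$ be regular at scale $L$, and let $F$ be a gradient observable of $B_\ell$. Below, $\nu,\nu'$ range over the $(r,N)$-states, for each $r=L/K^j\ge\ell$.*

1. *If always $\|\nu-\nu'\|_{B_{4r/M}}\le\frac12M^{-a}$, then*
$$\|\mu-\mu'\|_{B_\ell}\le C(\ell/L)^a\quad\text{and}\quad\big\|\mu(F\mid h|_{B_{3L}^c})-\mu(F)\big\|_p\le C(\ell/L)^{a'}.$$
2. *If always $\|\Pi\nu\|_{B_{4r/M}}\le\frac12M^{-a}$, and $F$ is odd and rotation invariant, then*
$$\big\|\mu(F\mid h|_{B_{3L}^c})\big\|_p\le C(\ell/L)^{a'}.$$

*The constants depend on $a,a',M,p$, the regularity constants and the moments of $F$.*

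*Proof.* Let $\sigma$ be a signed measure of norm at most $2$ that is Gibbs in $B_{3L}$. Assume that it has total mass zero in case (1), and that $\Pi\sigma=\sigma$ in case (2).

Write $M=K^s$ and $L_j=L/K^j$. Let $\sigma_j$ be the restriction of $\sigma$ to gradient observables of $B_{3L_j+1}$. Let $t_j$ be its norm, and put $q_j(n)=q_{L_j}(|\sigma_j|,n)$. Apply (S) to the positive and negative parts of $\sigma_j$, and apply (3.2) to $|\sigma_j|$. This gives
$$t_{j+s}\le\tfrac12M^{-a}t_j+2q_j(N),\qquad q_j(N)\le q_0(N\theta^{-j})+C\sum_{i=1}^je^{-cN\theta^{-i}}t_{j-i}.$$
Choose $C_*$ so that $C\sum_ie^{-cN\theta^{-i}}K^{3i}\le M^{-a}/8$. By induction, as long as $L_j\ge\ell$,
$$t_j\le8M^aA(\sigma)K^{-aj},\qquad A(\sigma)=1+\max_{i:\,L_i\ge\ell}K^{ai}q_0(N\theta^{-i}).$$

Apply this with $\sigma=\mu-\mu'$, with $\sigma=\mu^y_{B_{3L}}-\mu$, or with $\sigma=\Pi\mu^y_{B_{3L}}$. In the last two cases, regularity bounds every moment of $A(\sigma)$ when $y$ is sampled from $\mu$. Finally, truncate $F$ symmetrically at height $(L/\ell)^{a-a'}$. ∎

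### 3.3 Mixing

**Lemma 3.7.** *Let $U_1\subset\dots\subset U_4\subset D$ be strictly nested concentric boxes. Consider a flat measure on $D$, possibly with a mass supported in $U_4$. Put $\varepsilon=\sum_{i\le3}\mathbb P(U_i\leftrightarrow U_{i+1}^c)$. The joint law of $h|_{U_1}$ and $h|_{U_4^c}$ is within $C\varepsilon$, in total variation, of a product $\lambda\otimes\lambda'$ in which $\lambda$ does not depend on $D$.*

*Proof.* Let $\lambda_0$ be the law of $|h|$ on $U_2$ under the flat measure on $U_3$ with the same mass. Given $|h|$ outside $U_3$, the law of $|h|$ on $U_2$ has an increasing density with respect to $\lambda_0$, by the lattice condition. Their distance is therefore attained on an increasing event.

Reveal the clusters meeting $U_3^c$. If they avoid $U_2$, the conditional law on $U_2$ is dominated by $\lambda_0$, by (A). So the mean distance is at most $2\,\mathbb P(U_2\leftrightarrow U_3^c)$.

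Now fix $|h|$. Couple $\omega$ monotonically with the FK model that keeps only the edges inside $U_2$ and those outside $U_3$, by exploring the clusters of $U_3\setminus U_2$. The clusters meeting $U_1$ or $U_4^c$ agree unless $U_1\leftrightarrow U_2^c$ or $U_3\leftrightarrow U_4^c$. In the second model, the signs in the two regions are drawn independently, each from the values of $|h|$ in its own region. ∎

**Proposition 3.8.** *The conclusions of Lemma 3.6(1) hold for some $a>a'>0$ and all $\ell\le L$.*

*Proof.* Take $N=2C_*$ and define $a$ by $M^a=2$. Let $\nu=\mu_D^\xi$ be an $(r,N)$-state, shifted so that $|\xi|\le N$. Apply Lemma 3.7 to $\mu_D$ with $U_1=B_{4r/M}$, $U_4=B_{r/2K_0}$ and geometrically spaced boxes in between.

By Lemma 3.3, as $M\to\infty$ the conditional law on $U_1$, given the boundary values of $U_4$, approaches $\lambda$ in $\mu_D$-probability. By Lemma 3.2 the same holds under $\nu$. So the hypothesis of Lemma 3.6(1) holds for some large $M$ and all large $r$. The remaining bounded scales are absorbed in the constant. ∎

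For rough $\beta$, it follows that the gradients of $\mu_L$ converge to a measure $\mu_\infty$. This measure is Gibbs, regular at all scales, continuous in $\beta$, and invariant under all lattice symmetries. It satisfies Gaussian domination. It is also reflection positive across horizontal, vertical and diagonal lines of sites.

### 3.4 Massive walls

Let $L$ be dyadic, let $V\subset\mathbb R^2$ be a finite union of dyadic squares, and let $m>0$. Let $\Theta$ be the weight
$$\exp\Big(-\frac{m^2}{2L^2}\sum_{x\in LV}h_x^2\Big),$$
normalized to have mean one. Under $\mu_\infty$ we first sum the weight over all integer shifts of $h$. Let $P_\ell$ average over dyadic blocks of side $\ell$, and define $\Theta_\varepsilon$ in the same way from $P_{\varepsilon L}h$.

**Lemma 3.9.** *Consider $\mu_\infty$, or a flat measure with $D\subset B_{RL}$ and $\operatorname{dist}(LV,D^c)\ge L/R$. Uniformly in $L$ and $D$, the norm $\|\Theta\|_p$ is bounded, and $\|\Theta-\Theta_\varepsilon\|_p\to0$ as $\varepsilon\to0$.*

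*Proof.* By orthogonality,
$$L^{-2}\sum_{LV}h^2=L^{-2}\sum_{LV}(P_{\varepsilon L}h)^2+\sum_{\ell\le\varepsilon L}T_\ell,\qquad T_\ell=L^{-2}\sum_{LV}(P_{\ell/2}h-P_\ell h)^2 .$$
Here $T_\ell$ is $(\ell/L)^2$ times a sum, over blocks, of non-negative gradient observables with bounded moments. We claim that, with $\gamma>0$ independent of $p$,
$$\|T_\ell-\mathbb ET_\ell\|_p\le C_p(\ell/L)^\gamma.\tag{3.3}$$

Expand the $p$-th moment for even $p$, and put $r=\sqrt{\ell L}$. Call a block in a $p$-tuple isolated if it is at distance more than $10r$ from the others. Suppose at least $p/2$ blocks are isolated. Conditioning outside boxes of radius $3r$ around them, Proposition 3.8 bounds the term by $C(\ell/r)^{a'p/2}$. The other tuples form a fraction at most $C(r/L)^{p/2}$ of all tuples. This proves (3.3).

We finish with Nelson's argument [N]. Since $T_\ell\ge0$, the $k$ largest scales contribute at least $-Ck$ to any partial sum of the terms $T_\ell-\mathbb ET_\ell$. By (3.3), such a sum is below $-Ck-1$ with probability at most $C_p2^{-\gamma pk}$, for every $p$. So all its negative exponential moments are bounded. The factor coming from the coarsest block averages is bounded above, and is tight away from zero. The lemma follows. ∎

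**Lemma 3.10.** *Consider a flat measure with a mass. Suppose $B_{K_0r}(x)$ and $B_{K_0r}(z)$ are disjoint, lie in the domain and carry no mass. Let $\rho_x$ be the uniform probability on $B_r(x)$. Then*
$$\mathbb P\big(B_r(x)\leftrightarrow B_r(z)\big)\le C\,\mathbb E[h(\rho_x)h(\rho_z)].$$

*Proof.* Let $S_x$ be the sum of $\rho_x(u)|h_u|$ over those $u$ that are connected within $B_{8r}(x)$ to a circuit of $\omega$ surrounding $B_{4r}(x)$. This is an increasing function of $(|h|,\omega)$. Inside a positive circuit the mean height is at least $1$. So (A) and Lemma 3.1(1) give $\mathbb ES_x\ge c$.

A connection between the two boxes crosses all these circuits. Hence $\mathbb E[h(\rho_x)h(\rho_z)]\ge\mathbb E[S_xS_z;\,B_r(x)\leftrightarrow B_r(z)]$, and positive association finishes the proof. ∎

The lemma also applies to $\mu_\infty$ with a mass, with the integer shift summed over. Indeed, this is a limit of finite models in which the boundary is a single free vertex.

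## 4 Scales at which the covariance is Gaussian

Put $d_\ell(\kappa)=\ell^{-2}\|G_\ell-\kappa(-\Delta_{B_\ell})^{-1}\|$, where $\Delta$ is the graph Laplacian.

**Definition 4.1.** Let $\kappa>0$. A sequence $(\beta_n,L_n)$ with $L_n\to\infty$ is *$\kappa$-Gaussian* if $\beta_n$ is rough up to scale $L_n$ and, for every $R$, $d_\ell(\kappa)\to0$ uniformly in $\ell\in[L_n/R,RL_n]$.

Gaussian domination gives $G_\ell\le C(-\Delta_{B_\ell})^{-1}$. So convergence in this norm is equivalent to convergence against smooth test functions, and it extends to all test functions of finite energy.

In this section we fix a $\kappa$-Gaussian sequence and write $L=L_n$. From Section 4.2 on we take $L$ dyadic, which is no loss of generality. Put $X(\psi)=\sum_e\nabla_eh\,\nabla_e\psi(\cdot/L)$.

### 4.1 A conditional central limit theorem

**Lemma 4.2.** *Let $U$ be open, with $LU\cap\mathbb Z^2\subset D\subset B_{RL}$ and $|\xi|\le N$. For $\psi\in C_c^\infty(U)$, the conditional law of $X(\psi)$ under $\mu_D^\xi$, given $h$ outside $LU$, converges in probability to $\mathcal N(0,\kappa\|\nabla\psi\|^2)$.*

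*If $\xi=0$ and $U$ is a disc, a square or a square annulus, then $h$ minus its harmonic extension into $LU$ converges to $\sqrt\kappa\,\Gamma_U$ in the same sense.*

*Proof.* Let $u$ have finite energy and be supported in a small box $B\subset U$. Under $\mu_D$, the variance of $X(u)$ is at most $\kappa\|\nabla u\|^2+o(1)$, by comparison with $B_{RL}$. Its conditional variance given $h$ outside $LB$ is at least $\kappa\|\nabla u\|^2-o(1)$, by Lemma 2.1(3). So the conditional mean tends to $0$, and conditional covariances tend to their Gaussian values. By Lemma 3.2 and the moment bounds from (M), the same holds under $\mu_D^\xi$.

Use a partition of unity to write $\psi=\sum_j\psi_j$. There are $O(\varepsilon^{-2})$ terms, each of bounded energy and supported in a box $B^j$ of side $\varepsilon$.

Let $F=e^{itX(\psi)}G$, where $|G|\le1$ and $G$ depends on $h$ outside $LU$. Let $u_j$ be the projection of $t\psi$, in the lattice Dirichlet form, onto functions supported in $B^j$. Then $\|X(u_j)\|_p=O(\varepsilon^2)$, and $F_j=Fe^{-iX(u_j)}$ depends only on $h$ outside $LB^j$. Hence
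$$\mathbb E[X(\psi_j)F]=\mathbb E\big[X(\psi_j)(1+iX(u_j))F_j\big]+O(\varepsilon^4)=i\kappa t\langle\nabla\psi_j,\nabla\psi\rangle\,\mathbb EF+O(\varepsilon^4)+o(1).$$
Sum over $j$ and let $\varepsilon\to0$. We get $\frac d{dt}\mathbb EF=-\kappa t\|\nabla\psi\|^2\mathbb EF+o(1)$, uniformly in $G$. This proves the first claim. The second follows by density and Gaussian domination. ∎

We record a Gaussian identity. For a function $H$, put
$$\mathcal E_m(H)=\min_{u\in H_0^1(U)}\Big(\|\nabla u\|^2+\kappa m^2\int_V(H+u)^2\Big).$$
Completing the square shows that adding $H$ to $\sqrt\kappa\,\Gamma_U$ multiplies the mean of the block-averaged mass weight by a factor which, as $\varepsilon\to0$, tends to
$$e^{-\mathcal E_m(H)/2\kappa}.\tag{4.1}$$

### 4.2 The lower bound

**Proposition 4.3.** *If a $\kappa$-Gaussian sequence exists, then $\kappa\ge2/\pi$.*

*Proof.* On $B_L$, impose the value $0$ on the left and right sides, $1$ on the bottom and $\pm1$ on the top. Denote the measures by $\mu_\pm$ and the partition functions by $Z_\pm$. Flipping the clusters attached to the top gives, for any function $F$ of $|h|$,
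$$Z_-\,\mu_-(F)=Z_+\,\mu_+(F;\ \text{top}\not\leftrightarrow\text{bottom}).$$
A vertical crossing by $\{h\ge1\}$ and a horizontal crossing by $\{h\le0\}$ are disjoint events. They have equal probability under $\mu_+$, by a quarter turn composed with $h\mapsto1-h$. So $Z_-\ge Z_+/2$, and for $F\ge0$,
$$\mu_-(F)\le2\mu_+(F).\tag{4.2}$$

Let $H_b$ and $H_t$ be the harmonic measures of the bottom and top of $Q$. We claim that the field under $\mu_\pm$ converges to $\sqrt\kappa\,\Gamma_Q+H_b\pm H_t$.

By Lemma 4.2, every subsequential limit has the form $\sqrt\kappa\,\Gamma_Q+H$ with $H$ harmonic. Test it against smoothed harmonic measures that approach $\partial Q$. Their energies tend to zero, so (M) gives $|H|\le1$.

To identify $H$, let $f$ be a probability density near a short boundary segment with value $k$, and suppose $f$ can be routed to that segment with small energy. It suffices to show that $h(f_L)-k$ is small. Subtract $k$. By (M) and symmetry, we may replace the values on the other three sides by $2$. Now double the square across the side in question, with value $2$ all around, and keep the value $0$ only on the segment. By (A) this increases the second moment of $h(f_L)$. The result is a two-terminal model conditioned on height difference $2$. That event has probability at least $c$ by Lemma 3.1(3). Gaussian domination then shows that the second moment is small, which proves the claim.

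Take $V=[-1+\delta,1-\delta]\times[-\frac12,\frac12]$, and apply (4.2) to $F=\min(\Theta,T)$, with $\Theta$ normalized under $\mu_L$. By (3.3) and Lemma 3.2, applied in small subsquares of $V$, we may replace $\Theta$ by $\Theta_\varepsilon$. The Gaussian limits of $\Theta_\varepsilon$ have second moments bounded uniformly in $\varepsilon$. Letting $T\to\infty$ and using (4.1), we get
$$\tfrac12\le e^{-2\mathcal E_m(H_b,H_t)/\kappa},$$
where $\mathcal E_m(\cdot,\cdot)$ is the associated bilinear form.

Let $\delta\to0$ and then $m\to\infty$. The minimizers tend to functions $u_b,u_t\in H^1_0(Q)$. Here $H_b+u_b$ vanishes on and above the strip $|x_2|\le\frac12$, and $H_t+u_t$ vanishes on and below it. So $\mathcal E_m(H_b,H_t)$ tends to
$$\int\nabla u_b\cdot\nabla u_t=-\int\nabla H_b\cdot\nabla(H_t+u_t)=-\int_{\rm top}\partial_nH_b=\frac{\log2}\pi .$$
For the last equality, map $Q$ to the half-plane. The flux becomes $\frac1\pi\iint(x-y)^{-2}dx\,dy$ over the two arcs. This is $\frac1\pi$ times the logarithm of a cross-ratio, which equals $2$ for the square. We conclude that $\frac12\le2^{-2/\pi\kappa}$. ∎

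### 4.3 The influence of a boundary condition

Let $Y$ be the harmonic extension into $B_{13L}$ of the values of $h$ outside $B_{13L}$. We rescale and interpolate it, and view it as an element of $C([-12,12]^2)$. The next proposition says that $Y$ carries all the information that reaches $B_L$.

**Proposition 4.4.** *Fix $R$ and $\delta>0$. There are probability kernels $k_n$, from $C([-12,12]^2)$ to configurations on $B_L$, which are equicontinuous in total variation on bounded sets and satisfy*
$$\limsup_n\ \sup_{B_{14L}\subset D\subset B_{RL}}\mu_D\Big(\big\|\operatorname{Law}\big(h|_{B_L}\ \big|\ h|_{B_{13L}^c}\big)-k_n(Y,\cdot)\big\|\Big)\le\delta .$$

*Proof.* Write $\mathbf x=h|_{B_L}$ and $\mathbf y=h|_{B_{13L}^c}$. Let $U$ be the annulus $1<|z|_\infty<13$. Let $V$ be the union of the three square annuli of width $1$ centered at the radii $3$, $7$ and $11$.

By Lemmas 3.9 and 4.2, the covariance of $\Theta\mu_{RL}$ converges to $(-\Delta/\kappa+m^21_V)^{-1}$. Between opposite sides of a wall, this tends to $0$ as $m\to\infty$. Apply Lemma 3.10 to finitely many small boxes on either side of each wall, and use (A) to pass from $B_{RL}$ to $D$. Lemma 3.7, with radii $L,5L,9L,13L$, then gives the following. For large $n$, the law of $(\mathbf x,\mathbf y)$ under $\Theta\mu_D$ is within $\varepsilon(m)$ of a product $\lambda\otimes\lambda'$. Here $\varepsilon(m)\to0$, and $\lambda$ does not depend on $D$.

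The harmonic interpolation of $(\mathbf x,\mathbf y)$ in $U$ is a sum $H_{\mathbf x}+H_{\mathbf y}$, each term vanishing on the opposite boundary. Near $V$, the term $H_{\mathbf y}$ is a bounded linear function of $Y$. By Lemmas 3.9 and 4.2 and by (4.1),
$$\mu_D(\Theta\mid\mathbf x,\mathbf y)=\gamma^{-1}e^{-\mathcal E_m(H_{\mathbf x}+H_{\mathbf y})/2\kappa}+o(1)\quad\text{in }L^1(\mu_D),$$
where $\gamma\le1$ is the normalizing constant.

Let $\mathcal G$ be the event that $|H_{\mathbf x}|,|H_{\mathbf y}|\le T$ on a fixed neighborhood of $V$. By Gaussian domination, $\mu_D(\mathcal G)\to1$ as $T\to\infty$, uniformly. On $\mathcal G$ we have $\mathcal E_m\le CT^2$ *uniformly in $m$*: take $u$ to be a cutoff of $-H_{\mathbf x}-H_{\mathbf y}$.

Now divide by the conditional density. On $\mathcal G$, the law of $(\mathbf x,\mathbf y)$ under $\mu_D$ is within $e^{CT^2}\varepsilon(m)+o(1)$ of
$$\gamma\,e^{\mathcal E_m(H_{\mathbf x}+H_{\mathbf y})/2\kappa}\,\lambda(d\mathbf x)\,\lambda'(d\mathbf y).$$
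Choose $T$ large and then $m$ large. The kernels
$$k_n(Y,d\mathbf x)\propto1_{|H_{\mathbf x}|\le T}\;e^{\mathcal E_m(H_{\mathbf x}+H_{\mathbf y})/2\kappa}\,\lambda(d\mathbf x)$$
then give the required approximation. They are equicontinuous because $\mathcal E_m$ is a bounded quadratic form on $L^2(V)$. ∎

**Proposition 4.5** (Contraction). *There is $C=C(\kappa)$ such that, for all large $M$, all $N$, and any $(ML_n,N)$-states $\nu_n$,*
$$\limsup_n\|\Pi\nu_n\|_{B_{L_n}}\le C(1+N)^3M^{-\min(\pi\kappa,3)} .$$

*Proof.* Shift so that $0\le\xi\le N$. Since $\kappa\ge2/\pi$ and $c_0\le1/100$, each $\beta_n$ with $n$ large is rough up to scale $ML$.

Let $U$ be the disc of radius $\varrho=M/2K_0$. By Lemmas 4.2 and 3.2, along a subsequence the field in $U$ converges to $\varphi=\sqrt\kappa\,\Gamma_U+H$, with $H$ harmonic and independent of $\Gamma_U$. Likewise $Y$ converges to the corresponding harmonic extension of $\varphi$. Let $S$ be the maximum of $|H|$ on $U/2$. By (M) and Gaussian domination, $\mathbb ES^3\le C(1+N)^3$.

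Put $\hat Y=Y-\lfloor Y(0)\rfloor$. The integer $\lfloor Y(0)\rfloor$ is tight, and the conditional law of the gradients on $B_L$ is unchanged by integer shifts. So Proposition 4.4 and Lemma 3.2 show that this conditional law is given by $k_n(\hat Y,\cdot)$, up to an arbitrarily small error. The same kernel works for all eight measures that make up $\Pi\nu_n$.

By equicontinuity, $\limsup\|\Pi\nu_n\|_{B_L}$ is at most the norm of $\Pi$ applied to the limit law of $Y$ modulo $\mathbb Z$. This limit is a function of $\varphi$ on the disc of radius $20$.

Let $\alpha$ be the average of $\Gamma_U$ on the circle of radius $40$. It has variance $\frac1{2\pi}\log(\varrho/40)$, and it is independent of $\Gamma^\circ=\Gamma_U-\alpha$ inside that circle. Given $H$, the field modulo $\mathbb Z$ is determined by the independent pair
$$\big(\sqrt\kappa\,\alpha+H(0)\big)\bmod1,\qquad\sqrt\kappa\,\Gamma^\circ+H-H(0).$$
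By Fourier series, the first coordinate is within $C\varrho^{-\pi\kappa}$ of uniform.

For the second, let $\chi$ be a radial cutoff equal to $1$ up to radius $20$ and to $0$ beyond radius $30$. Put $g=\chi(H-H(0))/\sqrt\kappa$, so that $\|\nabla g\|\le CS/\varrho$. The Cameron–Martin density of the shift is $\exp(\zeta-\|\nabla g\|^2/2)$, where $\zeta=\langle\nabla\Gamma^\circ,\nabla g\rangle$. Its odd part is $\zeta+O(\|\nabla g\|^3)$ in $L^1$.

Averaging over quarter turns removes the harmonics of degrees $1$, $2$ and $3$ from $H-H(0)$. The averaged $\zeta$ is therefore $O(S\varrho^{-4})$. Altogether the norm is at most $C\,\mathbb E[\varrho^{-\pi\kappa}+S^3\varrho^{-3}+S\varrho^{-4}]$. ∎

## 5 Existence of Gaussian scales

Here $\beta_n\in J$ are rough and $L_n\to\infty$. Reflection positivity has been used to identify Gaussian limits of other height functions in [DKLM, ADHLM, O3].

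By Gaussian domination, $\mu_\infty$ has a spectral density $0\le\hat G(k)\le C|k|^{-2}$. That is, $\operatorname{Var}h(f)=(2\pi)^{-2}\int|\hat f|^2\hat G$ whenever $\sum f=0$. Put
$$s_{\beta,L}(k)=|k/L|^2\,\hat G(k/L).$$
These functions are uniformly bounded. Let $s$ be a weak limit of $s_{\beta_n,L_n}$.

**Lemma 5.1.** *The function $s$ is non-decreasing in $|k_1|$ and in $|k_2|$. Consequently the constants $\inf s$ and $\sup s$ are also such limits, along a subsequence of $\beta_n$ and other scales.*

*Proof.* The density $S=s/|k|^2$ is reflection positive across both axes and both diagonals. In orthonormal coordinates adapted to any of these reflections, it has the Källén–Lehmann representation
$$S(k)\,dk=\int_{E>0}\frac{2E}{E^2+k_1^2}\,dk_1\,\rho(dE,dk_2),\qquad\rho\ge0 .$$
The bound on $S$ gives $\rho(E\le r,\ P\le|k_2|\le2P)\le Cr/P$ for $r\le P$. It also gives $\rho(r\le E\le2r,\ |k_2|\le r)\le C$.

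For $u>0$, up to an affine function and a constant factor, the covariance kernel is
$$\Phi(u,v)=\int\big(e^{-uE}\cos vk_2-e^{-E}\big)\,d\rho .$$
For real $v$ this is holomorphic in $\operatorname{Re}u>0$. In each sector $|\arg u|\le\vartheta<\pi/2$ it is bounded by a polynomial in $|u|$, $|u|^{-1}$ and $|v|$.

Now use the diagonal coordinates $(x\pm y)/\sqrt2=e^{t_\pm}$ on the sector $x>|y|$. By the two diagonal reflections, the kernel extends in each of $t_+$ and $t_-$ separately to $|\operatorname{Im}t_\pm|\le\vartheta$, with at most exponential growth. It therefore extends jointly to $|\operatorname{Im}t_+|+|\operatorname{Im}t_-|<\vartheta$, again with at most exponential growth. This is Bernstein's cross theorem: after multiplication by a Gaussian, the Fourier transform at $(\eta_+,\eta_-)$ is $O(e^{-\vartheta\max|\eta_\pm|})$.

In particular the kernel extends analytically to $y=i\tau x$ for $0\le\tau<1$, and grows at most polynomially in $x$ there.

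Return to the axis coordinates. If the Fourier transform of a positive measure continues analytically along an imaginary segment, then the measure has the corresponding exponential moments. So
$$\int e^{-xE}\big(\cosh(\tau xk_2)-1\big)\,d\rho$$
is finite and grows at most polynomially in $x$. This forces $E\ge|k_2|$ for $\rho$-almost every point.

Then $(k_1^2+k_2^2)/(k_1^2+E^2)$ is non-decreasing in $|k_1|$, and hence so is $s$. Symmetry handles $k_2$. Finally, $s(t\,\cdot)$ tends to $\inf s$ as $t\to0$ and to $\sup s$ as $t\to\infty$, and a diagonal argument applies. ∎

**Proposition 5.2.** *If $s$ is a constant $\kappa$, then $\kappa>0$ and $(\beta_n,L_n)$ is $\kappa$-Gaussian.*

*Proof.* We may take $L=L_n$ dyadic. Lemma 2.1(2) bounds the limits of the rescaled matrices $G_\ell$ above by $\kappa(-\Delta)^{-1}$. Roughness then gives $\kappa>0$. It remains to prove the matching lower bound.

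*Step 1: a central limit theorem for $\mu_\infty$.* Extend $X(u)$ to functions $u$ of finite energy by discretizing $\nabla u$. Let $\mathcal F_t$ be generated by the gradients in $\{x_1\le tL\}$. We use two facts.

- If $u$ is supported in $\{x_1\ge t\}$, then $\mathbb E[X(u)\mid\mathcal F_t]\to0$ in $L^2$. Indeed, reflection positivity bounds its squared norm by the covariance of $X(u)$ with its mirror image, and this tends to $0$.
- If $u$ is harmonic in $\{x_1>t\}$, then $X(u)$ is within $o(1)$ of an $\mathcal F_t$-measurable variable. Indeed, $\nabla u$ differs from a vector field supported in $\{x_1\le t\}$ by a divergence-free field.

Take $u\in C_c^\infty(\{x_1>t_0\})$ and put $t_j=t_0+j\varepsilon$. Let $u^t$ be the projection of $u$ onto functions supported in $\{x_1\ge t\}$; there it equals $u$ minus the Poisson extension of $u(t,\cdot)$. Put $u_j=u^{t_{j-1}}-u^{t_j}$. By the two facts, the variables $X(u_j)$ are martingale differences up to $o(1)$, and they sum to $X(u)$. The Poisson formula gives
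$$\nabla u_j=a_j(x_2)\,e_1\,1_{t_{j-1}<x_1<t_j}+O(\varepsilon)\quad\text{in }L^2,$$
where the $a_j$ lie in a fixed compact subset of $L^2(\mathbb R)$. In particular $\sum_j\mathbb EX(u_j)^4=O(\varepsilon)$.

We claim that for each $\delta>0$ there is $K'$ such that, for small $\varepsilon$ and large $n$,
$$\mathbb E\Big|\,\mathbb E\big[X(u_j)^2\mid\mathcal F_{t_{j-K'}}\big]-\kappa\|\nabla u_j\|^2\Big|\le\delta\varepsilon.\tag{5.1}$$
The mean is correct, so it suffices to prove a matching deterministic lower bound for the main term $L^{-1}\sum_ya_j(y/L)\eta_y$. Here $\eta_y=h(t_jL,y)-h(t_{j-1}L,y)$.

Put $\ell=\varepsilon L$. By Lemma 2.1(3), the conditional variance of this term is at least its variance in the flat vertical strip of half-width $K'\ell$. In that strip, the sequence $\eta$ is reflection positive through both sites and edges, because $w$ is positive definite. Its spectral density $\varsigma(p)$ is therefore non-increasing in $|p|$. Gaussian domination gives $\varsigma\le C\ell$.

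Under $\mu_\infty$, the sum of $\eta$ over $R\ell$ consecutive rows has variance $(\kappa-o_R(1))R\ell^2$ for large $n$. By Proposition 3.8 and Lemma 2.1(2), the variance in the strip is at least this much, up to a small error, once $K'\gg R$. Since $\varsigma$ is monotone and bounded, $\varsigma(p)\ge(\kappa-o_R(1))\ell$ for $|p|\le1/(R^2\ell)$. As $\varepsilon\to0$, the Fourier transform of $a_j(\cdot/L)$ concentrates in this range. This proves (5.1).

By (5.1), $\sum_jX(u_j)^2\to\kappa\|\nabla u\|^2$ in probability as $n\to\infty$ and then $\varepsilon\to0$. The martingale central limit theorem [HH, Theorem 3.2] shows that $X(u)$ converges to $\mathcal N(0,\kappa\|\nabla u\|^2)$, also conditionally on $\mathcal F_{t_0}$.

Next let $g$ be a smooth test function, discretized so that its lattice sum is a non-zero multiple of $2\pi$. Sweep it onto the line $x_1=-T$. This writes $e^{ih(g_L)}$, up to $o(1)$, as $e^{iX(u)}$ times an $\mathcal F_{-T}$-measurable phase, and $\|\nabla u\|\to\infty$ as $T\to\infty$. So $\mathbb Ee^{ih(g_L)}\to0$. Thus any macroscopic average of $h$ becomes uniform modulo $1$ and independent of the limiting gradient field.

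*Step 2: passing to a box.* Let $\ell_n/L$ converge to a positive limit, and let $f$ be supported inside the limiting square. Take a thin square annulus $V$ that lies just inside that square and surrounds the support of $f$. Add the mass $m$ on $V$ to $\mu_\infty$.

By Step 1 and Lemma 3.9, the heights converge, with moments, to the Gaussian field of covariance $(-\Delta/\kappa+m^21_V)^{-1}$. Its variance against $f$ is at least $\kappa$ times the Dirichlet Green energy of $f$ in the square enclosed by $V$.

Reveal the clusters meeting $B_{\ell_n}^c$. By Lemma 3.10, the probability that they reach the support of $f_L$ tends to $0$ as $n\to\infty$ and then $m\to\infty$. If they do not reach it, then $h(f_L)$ is conditionally centered, with variance at most $\langle f_L,G_{\ell_n}f_L\rangle$ by Lemma 2.1(2). The limiting fourth moments are bounded uniformly in $m\ge1$. Letting $V$ approach the boundary of the square gives the lower bound. ∎

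## 6 Stability of the rough phase

**Proposition 6.1.** *If $(\beta_n,L_n)$ is $\kappa$-Gaussian with $\kappa>2/\pi$, then $\sup_{\ell\ge L_n}d_\ell(\kappa)\to0$. In particular, $\beta_n$ is rough for large $n$.*

*Proof.* The last claim follows from the first by (3.1). We may take $L_n$ dyadic.

Fix $2<a'<a<\min(\pi\kappa,3)$, and put $N=\lceil C_*(1+3\log M)\rceil$. Choose a power $M$ of $K$ so large that the bound of Proposition 4.5, for the ratio $M/4$, is at most $\frac14M^{-a}$.

By contradiction and Proposition 4.5, there is $\eta>0$ with the following property. The hypothesis of Lemma 3.6(2) holds at a dyadic scale $r\ge1/\eta$ whenever $\beta$ is rough up to scale $r$ and $d_\ell(\kappa)\le\eta$ on $[\eta r,r/\eta]$. We may decrease $\eta$ at will. In particular, we may assume that $d_\ell(\kappa)\le\eta$ implies $\|G_\ell\|\ge c_0\ell^2$.

Suppose that, along a subsequence, there is a first scale $\Lambda=\Lambda_n\ge L_n$ with $d_\Lambda(\kappa)>\eta$. Then $\Lambda/L_n\to\infty$. Moreover, the hypothesis of Lemma 3.6(2) holds at all dyadic scales between $L=L_n$ and $\eta\Lambda/2$. We show that $d_\Lambda(\kappa)\to0$, which is a contradiction.

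Work under $\mu_\Lambda$. Let $\chi$ be smooth and radial, with integral $1$ and support in the disc of radius $1/2$. Put
$$O_x=\sum_e\nabla_eh\,\nabla_e\chi\big((\cdot-x)/L\big).$$
This gradient observable is odd and invariant under rotations about $x$, and it has bounded moments. Let $x/\Lambda$ lie in a fixed compact subset of $Q$. For a small $\delta>0$, Lemma 3.6(2) gives
$$\big\|\mathbb E\big[O_x\mid h|_{B_r(x)^c}\big]\big\|_2\le C(L/r)^{a'},\qquad L\le r\le\delta\Lambda.\tag{6.1}$$

Fix $f\in C_c^\infty(Q)$ and put $F=f(\cdot/\Lambda)$. Fix a large $R$ and let $r_j=2^jRL$. Choose smooth functions $F_j$ with sum zero that equal $F$ on $B_{r_j}(x)$, vanish outside $B_{3r_j}(x)$, and are bounded by $C$. Stop at an index $j_*$ with $r_{j_*}$ of order $\delta\Lambda$. Then
$$F=F_0+\sum_{j<j_*}(F_{j+1}-F_j)+(F-F_{j_*}).$$
The $j$-th difference vanishes on $B_{r_j}(x)$, and its pairing with $h$ has $L^2$ norm at most $Cr_j^2$. The same holds for the last term with $j=j_*$. By (6.1) and $a'>2$,
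$$L^{-2}\big|\mathbb E[O_x\,h(F-F_0)]\big|\le C\sum_j(r_j/L)^{2-a'}\le CR^{2-a'} .$$

The product $L^{-2}O_xh(F_0)$ is a gradient observable at scale $RL$. By Proposition 3.8, we may compute its mean in the flat box $B_{R'L}(x)$, with an error that vanishes as $R'\to\infty$. Since $(\beta_n,L_n)$ is $\kappa$-Gaussian, the mean there is $\kappa f(x/\Lambda)+o(1)$. Let $n$, then $R'$, then $R$ tend to infinity. We obtain, uniformly in $x$,
$$L^{-2}\,\mathbb E[O_x\,h(F)]=\kappa f(x/\Lambda)+o(1).$$

Multiply by $\Lambda^{-2}\psi(x/\Lambda)$, where $\psi\in C_c^\infty(Q)$, and sum over $x$. Smoothing $\psi(\cdot/\Lambda)$ at scale $L\ll\Lambda$ changes it by $o(1)$ in energy. Hence
$$\mathbb E\Big[h(f_\Lambda)\sum_e\nabla_eh\,\nabla_e\psi(\cdot/\Lambda)\Big]\to\kappa\int\psi f .$$
Such $\psi$ are dense in $H_0^1(Q)$, so Gaussian domination gives $d_\Lambda(\kappa)\to0$. ∎

*Proof of Theorem 1.2.* Fix $\beta\le\beta_R$, choosing $J$ to contain it in its interior. Consider all limits of $s_{\beta,L}$ as $L\to\infty$. By Propositions 5.2 and 4.3, every constant limit is at least $2/\pi$.

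If some constant limit $\kappa$ exceeds $2/\pi$, then $d_L(\kappa)\to0$ by Proposition 6.1. By Proposition 5.2, every constant limit then equals $\kappa$. Otherwise, every constant limit equals $2/\pi$. In both cases there is a single constant limit $\kappa(\beta)$. By Lemma 5.1, every limit equals this constant. Proposition 5.2 gives $d_L(\kappa(\beta))\to0$, and Lemma 4.2 gives the convergence of the field.

For the variance, let $\rho_0=\delta_0$. For $j\ge1$ let $\rho_j$ be a smooth radial probability density on an annulus of radius $2^j$. Telescope $h_0$ into the terms $\zeta_j=h(\rho_j-\rho_{j+1})$, up to the scale $L$, with a last term of bounded variance. By Proposition 3.8, $|\mathbb E\zeta_i\zeta_j|\le C2^{-a'|i-j|}$. For fixed $i-j$ and $1\ll2^j\ll L$, the same proposition and the convergence of $d_\ell$ show that $\mathbb E\zeta_i\zeta_j$ approaches its Gaussian value. For each $j$, these values sum over $i$ to $\kappa(\beta)\log2/2\pi$. This gives the asymptotics.

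It remains to prove continuity. Let $\beta_n\to\beta$ with $\beta_n\le\beta_R$. By finite-volume continuity, $(\beta_n,L_n)$ is $\kappa(\beta)$-Gaussian if $L_n\to\infty$ slowly enough. If $\kappa(\beta)>2/\pi$, Proposition 6.1 gives $\kappa(\beta_n)\to\kappa(\beta)$.

Suppose instead that $\kappa(\beta)=2/\pi$ and, along a subsequence, $\liminf\kappa(\beta_n)>\kappa'>2/\pi$. Let $A_n(L)$ be the average of $s_{\beta_n,L}$ over $[0,1]^2$. Let $L_n$ be the first scale beyond a large constant at which $A_n=\kappa'$. By continuity of $\mu_\infty$ in $\beta$, we have $L_n\to\infty$.

A limit $s$ of $s_{\beta_n,L_n}$ has average $\kappa'$ on $[0,1]^2$, and average at most $\kappa'$ on $[0,t]^2$ for all $t\ge1$. By Lemma 5.1, $\sup s=\kappa'$, so $\kappa'$ is a constant limit along a subsequence of $\beta_n$. Propositions 5.2 and 6.1 give $\kappa(\beta_n)\to\kappa'$ along it, a contradiction. ∎

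*Proof of Theorem 1.1.* By Theorem 1.2, $\kappa(\beta_R)\ge2/\pi$. Suppose the inequality is strict, and take $\beta_n\downarrow\beta_R$ with $\beta_n>\beta_R$. If $L_n\to\infty$ slowly enough, then $(\beta_n,L_n)$ is $\kappa(\beta_R)$-Gaussian. By Proposition 6.1, $\beta_n$ is rough for large $n$. This contradicts the definition of $\beta_R$. Hence $\kappa(\beta_R)=2/\pi$, and Theorem 1.2 gives both claims. ∎

## References

[ADHLM] E. Averous, H. Duminil-Copin, T. He, P. Lammers, I. Manolescu. Conformal invariance of the six-vertex model's height function. arXiv:2610.07454.

[AHPS] M. Aizenman, M. Harel, R. Peled, J. Shapiro. Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498.

[AL] M. Avellaneda, F.-H. Lin. Compactness methods in the theory of homogenization. *Comm. Pure Appl. Math.* 40 (1987).

[BCF] W. K. Burton, N. Cabrera, F. C. Frank. The growth of crystals and the equilibrium structure of their surfaces. *Philos. Trans. Roy. Soc. A* 243 (1951).

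[BPR] R. Bauerschmidt, J. Park, P.-F. Rodriguez. The Discrete Gaussian model, I and II. *Ann. Probab.* 52 (2024).

[CP] O. Cohen-Alloro, R. Peled. Rarity of extremal edges in random surfaces and other theoretical applications of cluster algorithms. *Ann. Appl. Probab.* 30 (2020).

[CW] S. T. Chui, J. D. Weeks. Phase transition in the two-dimensional Coulomb gas, and the interfacial roughening transition. *Phys. Rev. B* 14 (1976).

[DKLM] H. Duminil-Copin, K. K. Kozlowski, P. Lammers, I. Manolescu. Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. arXiv:2603.06268.

[FS] J. Fröhlich, T. Spencer. The Kosterlitz–Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. *Comm. Math. Phys.* 81 (1981).

[G] J. Ginibre. General formulation of Griffiths' inequalities. *Comm. Math. Phys.* 16 (1970).

[HH] P. Hall, C. C. Heyde. *Martingale Limit Theory and Its Application.* Academic Press, 1980.

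[KST] L. Köhler-Schindler, V. Tassion. Crossing probabilities for planar percolation. *Duke Math. J.* 172 (2023).

[L] P. Lammers. A dichotomy theory for the height functions of the BKT transition. arXiv:2211.14365.

[LO] P. Lammers, S. Ott. Delocalisation and absolute-value-FKG in the solid-on-solid model. *Probab. Theory Related Fields* 188 (2024).

[MP] M. Mihailescu, R. Peled. Entropic repulsion to the middle layer. arXiv preprint, September 2026.

[N] E. Nelson. A quartic interaction in two dimensions. In *Mathematical Theory of Elementary Particles*, MIT Press, 1966.

[NK] D. R. Nelson, J. M. Kosterlitz. Universal jump in the superfluid density of two-dimensional superfluids. *Phys. Rev. Lett.* 39 (1977).

[O1] OpenAI. BKT universality for height and planar spin fields. Preprint, github.com/openai/math, 2026.

[O2] OpenAI. The critical correlation exponent of the planar XY model. Preprint, github.com/openai/math, 2026.

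[O3] OpenAI. The Gaussian free field limit of integer Lipschitz heights with two-arc boundary data. Preprint, github.com/openai/math, 2026.

[OS] S. Ott, F. Schweiger. Quantitative delocalization for solid-on-solid models at high temperature and arbitrary tilt. arXiv:2505.16804.

[RS] O. Regev, N. Stephens-Davidowitz. An inequality for Gaussians on lattices. *SIAM J. Discrete Math.* 31 (2017).
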